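\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{Extensive instability of a chain of rotors with small friction and small additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda_1\ge\dots\ge\lambda_{2N}$ be the Lyapunov exponents of a chain of $N$ rotors with nearest neighbor potential $V$, friction $\gamma$ and additive noise at temperature $\Theta$. Chaos in oscillator chains has long been expected to be extensive, but the available methods for weakly damped systems lose control as $N$ grows. We prove that for every non-constant analytic periodic $V$, every $\Theta>0$ and every $\kappa<1$, the sum of the positive exponents is at least $N\gamma(\log 1/\gamma)^\kappa$. This holds for all $N\ge2$ and all $\gamma$ below a threshold which does not depend on $N$.
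\end{abstract}

\noindent Keywords: rotor chain, Langevin dynamics, Lyapunov spectrum, extensive chaos, shear.\\
2020 Mathematics Subject Classification: 37H15, 60H10, 37A60, 82C31.

\section{Introduction}\label{sec intro}

Take $N\ge2$ rotors with angles $q_1,\dots,q_N\in\R/2\pi\Z$, joined in a chain with free ends. The potential energy is
$$
U(q)=\sum_{k=1}^{N-1}V(r_k),\qquad r_k=q_{k+1}-q_k,
$$
where $V$ is real analytic, $2\pi$-periodic and not constant. The standard example is $V(r)=1-\cos r$, the classical XY chain. Coupling each rotor to a heat bath gives
\begin{equation}\label{sde}
\begin{split}
dq_t&=p_t\,dt,\\
dp_t&=\bigl(-\nabla U(q_t)-\gamma p_t\bigr)dt+\sqrt{2\gamma\Theta}\,dW_t,
\end{split}
\end{equation}
with $\gamma,\Theta>0$ and $W$ a standard Brownian motion in $\R^N$. The process is ergodic, see \cite{MSH}. Its invariant probability measure $\mu$ has density proportional to $\exp\{-(|p|^2/2+U(q))/\Theta\}$. Under $\mu$ the $r_k$ and the $p_k$ are independent, with laws that depend on neither $N$ nor $\gamma$. We always start the process from $\mu$.

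The derivative process along a trajectory solves
\begin{equation}\label{lin}
\delta\ddot q_t+\gamma\,\delta\dot q_t+U''(q_t)\,\delta q_t=0 .
\end{equation}
Write $\lambda_1\ge\dots\ge\lambda_{2N}$ for its Lyapunov exponents, and put
$$
h(N,\gamma)=\sum_{i=1}^{2N}\max(\lambda_i,0).
$$
The chaos is called \emph{extensive} if $h(N,\gamma)$ is of order $N$ when $N\to\infty$ with $\gamma$ fixed.

The question of extensivity goes back to Ruelle \cite{Rue} and, for oscillator chains, to the computations of Livi, Politi and Ruffo \cite{LPR}. See also Sinai \cite{Sin}, and \cite{CCP} for numerical work on the rotor chain. Rigorous results on chaos in extended systems usually start from built-in hyperbolicity, as for the coupled expanding maps of \cite{BS}. No such structure is available for \eqref{sde}. Moreover $\sum_i\lambda_i=-\gamma N$, so even the sign of $\lambda_1$ depends on a competition with the friction.

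For one oscillator in a quartic well, Baxendale \cite{Bax} decides this competition by proving that $\lambda_1$ is asymptotic to a positive multiple of $\gamma^{1/3}$. (The friction is written $\e^2\beta$ there.) In a moving frame the Hamiltonian flow is a shear. After the rescaling of Pinsky and Wihstutz \cite{PW}, the shear is seen to magnify the small random kicks until they outweigh the friction; see also \cite{BG}.

In higher dimension the closest result is that of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}, who prove $\lambda_1/\gamma\to\infty$ for a class of weakly damped systems including Lorenz 96. It was extended to Galerkin--Navier--Stokes equations in \cite{BPS}. Their argument uses compactness in a fixed dimension, so the threshold for $\gamma$ depends on the dimension in an unknown way. Weakly dissipative many-particle systems are singled out in \cite[Section 1.3]{BBPS} as likely to need further ideas. In this paper we adapt the mechanism of \cite{Bax} to obtain a bound which is uniform in $N$.

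\subsection{Main result}

\begin{theorem}\label{thm main}
Fix $V$ as above, $\Theta>0$ and $0<\kappa<1$. There exists $\gamma_0=\gamma_0(V,\Theta,\kappa)>0$ such that
$$
h(N,\gamma)\ \ge\ N\gamma\Bigl(\log\frac1\gamma\Bigr)^{\kappa}
\qquad\text{for all }0<\gamma\le\gamma_0\text{ and all }N\ge2 .
$$
\end{theorem}

At most $N$ exponents are positive, and each is bounded by a constant $C_1=C_1(V)$; see Section \ref{sec det}. Thus for each fixed $\gamma\le\gamma_0$ the ratio $h(N,\gamma)/N$ stays between two positive constants. It also follows that $\inf_N\lambda_1>0$, and that the number of positive exponents is of order $N$. No condition is placed on the temperature or on the strength of the coupling. We know of no earlier proof of any of these three statements for a chain of smoothly coupled oscillators with a Langevin bath.

Related results are those of Blumenthal, Xue and Yang \cite{BXY} on noisy coupled standard maps with a large parameter, and of Drogin \cite{Dro} on quantitative Furstenberg theory for large random matrices.

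\begin{remark}
We do not expect the dependence on $\gamma$ to be sharp. The theorem gives no information at $\gamma=0$, and it does not assert that $h(N,\gamma)/N$ converges. The proof uses the periodicity of $V$, so it does not cover Fermi--Pasta--Ulam chains.
\end{remark}

\subsection{Structure of the paper}

The frame in \cite{Bax} comes from the integrability of one oscillator, and the shear is computed from the period. Neither is available for the chain. We use instead the frame carried by a reference trajectory, and we obtain shear from a topological argument.

Section \ref{sec det} expresses the sum of the top $N$ exponents through a determinant, which is also the reciprocal of a matrix coefficient of a unitary representation. Section \ref{sec frame} introduces the moving frame and gives a heuristic argument. Section \ref{sec ham} contains the estimates specific to rotors; the lower bound on the shear is Theorem \ref{thm shear}.

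In Section \ref{sec kicks} we extract from the noise a family of conditionally independent kicks, grouped in space-time boxes. Theorem \ref{thm order} shows that the boxes may be applied one after another, and Theorem \ref{thm box} bounds the contribution of one box. These results are combined in Section \ref{sec proof}. Appendix \ref{sec app} proves a dimension-free spectral gap for a general pair of kicks.

Constants $c,C>0$ may change from line to line. They may depend on $V$, $\Theta$ and the parameter $\e$ of Section \ref{sec ham}, but never on $N$ or $\gamma$.

\section{A determinant formula for the exponents}\label{sec det}

Let $d_k=e_{k+1}-e_k\in\R^N$, so that $U''(q)=\sum_kV''(r_k)d_kd_k^\top$. The substitution $y_t=e^{\gamma t/2}\delta q_t$ turns \eqref{lin} into
\begin{equation}\label{y}
\ddot y+\Bigl(\sum_kV''(r_k(t))\,d_kd_k^\top-\frac{\gamma^2}4\Bigr)y=0 .
\end{equation}
This equation makes sense along any continuous path $q$. Its propagator $\Phi_t$, acting on $(y,\dot y)$, is symplectic for $J=\begin{bmatrix}0&I\\-I&0\end{bmatrix}$. Hence the numbers $\lambda_i+\gamma/2$ are symmetric about $0$.

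For a symplectic matrix $\Phi$ with singular values $s_1\ge\dots\ge s_N\ge1$ and their reciprocals, define
$$
\Delta(\Phi)=\prod_{i=1}^N\frac{s_i+s_i^{-1}}2\ \ge\ \max\{1,\|\Phi\|/2\}.
$$
Let $\U(\Phi)\psi=\psi\circ\Phi^{-1}$ be the unitary representation on $L^2(\R^{2N})$. Let $\psi_*$ be the positive unit vector proportional to $e^{-|x|^2/2}$, and put $X=2^{-1/2}\begin{bmatrix}I\\-iI\end{bmatrix}$.

\begin{proposition}\label{prop det}
For every symplectic $\Phi$,
\begin{equation}\label{Delta}
\Delta(\Phi)=|\det X^*\Phi X|=\langle\psi_*,\U(\Phi)\psi_*\rangle^{-1}.
\end{equation}
For the system \eqref{sde},
\begin{equation}\label{h}
h(N,\gamma)\ge\lim_{t\to\infty}\frac1t\,\E\log\Delta(\Phi_t)-\frac{\gamma N}2 .
\end{equation}
\end{proposition}

\begin{proof}
The three expressions in \eqref{Delta} are unchanged when $\Phi$ is multiplied on either side by an orthogonal symplectic matrix. So we may take $\Phi=\operatorname{diag}(s_1,\dots,s_N,s_1^{-1},\dots,s_N^{-1})$, and then \eqref{Delta} is a direct calculation. Since $2^{-N}\prod s_i\le\Delta\le\prod s_i$ and the coefficients of \eqref{y} are bounded, the limit in \eqref{h} equals $\sum_{i\le N}(\lambda_i+\gamma/2)$.
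\end{proof}

The use of $\U$ to bound Lyapunov exponents from below is due to Furstenberg \cite{Fur} and Virtser \cite{Vir}.

Equation \eqref{y} has bounded nearest neighbor coefficients. Gronwall's inequality in an exponentially weighted norm therefore gives $C_1=C_1(V)$ such that, along any path and for $0\le\gamma\le1$,
\begin{equation}\label{LR}
\left\|\frac{\partial(y_k,\dot y_k)(t)}{\partial(y_l,\dot y_l)(s)}\right\|\le e^{C_1|t-s|-|k-l|}.
\end{equation}
Define the response function $G_{kl}(t,s)=d_k^\top y(t)$, where $y$ solves \eqref{y} with $y(s)=0$ and $\dot y(s)=d_l$. Then $G_{kl}$ and its first two $t$-derivatives are bounded by $Ce^{C_1|t-s|-|k-l|}$. Also $G_{kl}(s,s)=0$, and $\partial_tG_{kl}(s,s)=0$ when $|k-l|\ge2$.

\section{Moving frame for the derivative process}\label{sec frame}

Fix a reference path on $[0,t_*]$, with propagator $\Phi_t$. Let $\Sigma$ be a finite disjoint union of \emph{pieces} $\{k\}\times I$, where $k$ is a bond and $I$ is a time interval, and let $\HH=L^2(\Sigma)$. For $z=(k,t)$ let $A_z$ be the row vector $(d_k^\top,0)\Phi_t$. Define $A:\R^{2N}\to\HH$ by $(Ax)(z)=A_zx$. The antisymmetric operator $\Omega=AJA^\top$ has kernel
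$$
\Omega\bigl((k,t),(l,s)\bigr)=-G_{kl}(t,s).
$$

Now add a bounded real function $v(k,t)$, supported on $\Sigma$, to the coefficient $V''(r_k(t))$ in \eqref{y}. Write the new solution in the moving frame as $\Phi_tx_t$. Then
\begin{equation}\label{frame}
\dot x_t=\sum_kv(k,t)\,JA_{(k,t)}^\top A_{(k,t)}\,x_t .
\end{equation}
Each matrix in this sum is nilpotent of rank one. If $g$ is the propagator of \eqref{frame} over $[0,t_*]$, the new propagator of \eqref{y} is $\Phi_{t_*}g$.

We shall also run the pieces in a different order. An \emph{ordering} is a function $o$ on $\Sigma$ which has the form $t+\text{const}$ on each piece, where any two pieces have either the same constant or disjoint images. Let $g_o$ be the propagator obtained by letting the term $z$ of \eqref{frame} act at time $o(z)$. Let $K_o$ be the operator with kernel $\1\{o(z')<o(z)\}\,\Omega(z,z')$. The \emph{natural} ordering $o(k,t)=t$ gives $g_o=g$. Inner products on the complexification of $\HH$ are linear in the second variable.

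\begin{lemma}\label{lem frame}
For every ordering,
\begin{equation}\label{g}
g_o=I+JA^\top v(I-K_ov)^{-1}A .
\end{equation}
There is a finite rank operator $M$, independent of $v$ and $o$, such that $\Gamma_o=K_o-M$ is trace class, $\im\langle u,\Gamma_ou\rangle\ge0$ for all $u$, and
\begin{equation}\label{fred}
\Delta(\Phi_{t_*}g_o)=\Delta(\Phi_{t_*})\,\bigl|\det(I-\Gamma_ov)\bigr| .
\end{equation}
For any two orderings, $\Gamma_o-\Gamma_{o'}$ is real and symmetric.
\end{lemma}

Formula \eqref{fred} is a version of the Jost--Pais identity \cite{JP}.

\begin{proof}
The function $f(z)=A_zx_{o(z)}$ solves the Volterra equation $f=Ax_0+K_ovf$, where $x_0$ is the initial value. The final value is $x_0+JA^\top vf$. This gives \eqref{g}.

Since $G_{kl}(s,s)=0$, the operator $K_o$ maps $\HH$ boundedly into functions which are $H^2$ on each piece. So $K_o$ is trace class. Also $K_ov$ is quasinilpotent, and hence $\det(I-K_ov)=1$. The operator $K_o-\frac12\Omega$ has kernel $\frac12\operatorname{sgn}(o(z)-o(z'))\Omega(z,z')$, which is real and symmetric. This proves the last assertion.

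Write $\Phi=\Phi_{t_*}$, $\Pi=X(X^*\Phi X)^{-1}X^*\Phi$ and $M=A\Pi JA^\top$. By \eqref{g} and cyclicity of the determinant,
$$
\frac{\det X^*\Phi g_oX}{\det X^*\Phi X}=\det\bigl(I+Mv(I-K_ov)^{-1}\bigr)=\det(I-\Gamma_ov).
$$
This is \eqref{fred}.

Finally, $\Gamma_o=(K_o-\frac12\Omega)+A(\frac12I-\Pi)JA^\top$. The Hermitian form $Q(x)=ix^*Jx$ is preserved by $\Phi$. It is positive on $\operatorname{ran}\Pi=\operatorname{ran}X$ and negative on $\ker\Pi=\Phi^{-1}\operatorname{ran}\overline X$. Given $f\in\mathbb C^{2N}$, split $Jf=x+x'$ along these two spaces. Then
$$
\im f^*(\tfrac12I-\Pi)Jf=\tfrac12\im\,(x+x')^*J(x'-x)=\tfrac12\bigl(Q(x)-Q(x')\bigr)\ge0 .\qedhere
$$
\end{proof}

\subsection{Heuristic argument for Theorem \ref{thm main}}

In unit time the noise displaces a bond by about $\sqrt\gamma$, and so changes $V''(r_j)$ by the same order. Suppose this happens at two instants $s$ and $t$, and put $\sigma=|G_{jj}(t,s)|$. In the coordinates $(A_{(j,s)}x,A_{(j,t)}x)$ the two kicks in \eqref{frame} are
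$$
\begin{bmatrix}1&0\\ \sqrt\gamma\,\sigma\xi&1\end{bmatrix}
\qquad\text{and}\qquad
\begin{bmatrix}1&\sqrt\gamma\,\sigma\xi'\\0&1\end{bmatrix},
$$
with $\xi,\xi'$ random and of order one. As in \cite{Bax}, the shear $\sigma$ has multiplied the strength of the noise. Such a pair should contribute about $\gamma\sigma^2$ to $\log\Delta$. For one oscillator $\sigma\approx|t-s|$, and taking $|t-s|\approx1/\lambda_1$ recovers $\lambda_1\approx\gamma^{1/3}$.

For the chain we take $|t-s|$ of order at most $L=\log(1/\gamma)$, and we find a lag at which $\E\sigma^2$ is nearly $L^2$ or larger. By \eqref{LR}, kicks on bonds $10L$ apart almost commute over such times. Using one bond in every $10L$ gives a rate of about $\gamma L$ per rotor, against a loss of $\gamma/2$ from the friction.

The argument just given is only a guide. A real kick lasts for a positive time and has large rank. Also, Lyapunov exponents can drop under arbitrarily small perturbations, so ``almost commute'' needs justification. These points are treated in Appendix \ref{sec app} and Section \ref{sec order}.

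\section{Estimates for the Hamiltonian chain}\label{sec ham}

In this section $\gamma=0$, and the only randomness is the initial condition, which has law $\mu$. Fix a bond $j$, and let $x(t)\in\R$ be a continuous lift of $r_j(t)$. All estimates are uniform in $j$ and $N$. With $F=V'$ we have
\begin{equation}\label{r}
\ddot r_k=F(r_{k-1})+F(r_{k+1})-2F(r_k),
\end{equation}
where $F(r_0)$ and $F(r_N)$ are read as $0$. Note that $\min F<0<\max F$.

Choose $a<b<a+2\pi$ with $F(a)=\max F$ and $F(b)=\min F$. By \eqref{r}, at either end of $[a,b]$ the acceleration of $x$ cannot point inwards, whatever the rest of the chain is doing. This is the source of the shear.

Since $\ddot x$ is bounded, there are constants $v_1\ge v_0>0$ with the following properties, for trajectories with $x(0)\in[a,b]$. If $\dot x(0)=\pm v_0$, then $x$ leaves $[a-1,b+1]$ monotonically before time $1$. If $|\dot x(0)|\le v_0$, then $|\dot x|\le v_1$ until $x$ leaves $[a-1,b+1]$.

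By analyticity there is an integer $\nu\ge0$ such that $|V'''(r)|\ge c\dist(r,\{a,b\})^\nu$ near $a$ and $b$. Distances between angles are taken modulo $2\pi$. Also choose points $r^+,r^-$ and $\eta_0>0$ such that $\pm V'''\ge c$ within distance $3\eta_0$ of $r^\pm$.

Fix $0<\e<1/(100(\nu+1))$. For a large integer $T$ put
$$
m=T^\e,\qquad \rho=c_1m^{-2},\qquad \ell=\frac{\rho}{100(v_1+3)},
$$
where the small constant $c_1$ is chosen in Lemma \ref{lem exit}. We use the following terms.
\begin{itemize}
\item Bond $j$ is \emph{poised} if $\rho/2\le\dist(r_j,\{a,b\})\le3\rho$ and $|\dot r_j|\le v_1$. It is \emph{weakly poised} if $\rho/4\le\dist(r_j,\{a,b\})\le4\rho$ and $|\dot r_j|\le v_1+2$.
\item Bond $k$ has \emph{type} $\pm$ if $\dist(r_k,r^\pm)\le\eta_0$ and $|\dot r_k|\le1$. It has \emph{weak type} $\pm$ if $\dist(r_k,r^\pm)\le2\eta_0$ and $|\dot r_k|\le2$. The free end $k=N$ counts as having every type.
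\end{itemize}
Let $D(t)$ be the least $i\ge1$ such that both types occur among $j+1,\dots,j+i$ at time $t$. Alternate bonds have independent states under $\mu$, so
\begin{equation}\label{Dtail}
\PP(D(t)>i)\le Ce^{-ci}.
\end{equation}

For $S\ge0$ let $\sigma_S$ be the norm of the integral operator with kernel $G_{jj}(t,s)$, from $L^2[\ell,4\ell]$ to $L^2[S+\ell,S+4\ell]$. Let $\A_S$ be the event that bond $j$ is poised at some time in $[0,5\ell]$ and at some time in $[S,S+5\ell]$. Put $D_S=\max\{D(0),D(S)\}$.

\begin{theorem}\label{thm shear}
There is a constant $C_2$ with the following property. For all sufficiently large $T$, and all $N$ and $j$, there exists $S\in[1,2T]$ such that
$$
\E\Bigl[\frac{\sigma_S^2}{D_S}\,;\ \A_S,\ \sigma_S\ge T^{3/2},\ D_S\le C_2T\Bigr]\ge T^{2-22\e}.
$$
\end{theorem}

\subsection{Motion near the extreme forces}

Say that the trajectory \emph{lingers} on a time interval of length $m$ if $r_j$ stays within $5\rho$ of $a$, or within $5\rho$ of $b$, throughout that interval. Let $B$ be the event that it lingers on some subinterval of $[0,3T]$.

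\begin{lemma}\label{lem linger}
For large $T$ we have $\PP(B)\le T^{-10}$.
\end{lemma}

\begin{proof}
We treat $a$; the case of $b$ is the same. By stationarity and a union bound, it is enough to show that the probability of staying within $5\rho$ of $a$ on $[0,m/2]$ is smaller than any power of $1/m$.

Let $\phi$ be a smooth probability density supported in $(0,m/2)$, with $|\phi'|\le C/m^2$. Put
$$
u_k=\int\phi(t)\bigl(\max F-F(r_k(t))\bigr)dt\ \ge0 .
$$
In particular $u_0=u_N=\max F$. On the event in question $u_j\le C\rho^2$. By \eqref{r},
$$
u_{k+1}+u_{k-1}-2u_k=\int\phi'\dot r_k\,dt .
$$
Fix an integer $n$. By Jensen's and Markov's inequalities, outside an event of probability $C_nm^{-n}$ the average of $|\dot r_k|$ over $[0,m/2]$ is at most $\sqrt m$ for all bonds $j\le k\le j+n$. Then $u_{k+1}\le2u_k+Cm^{-1/2}$. So $u_k\le C_nm^{-1/2}$ for $j\le k\le\min(j+n,N)$.

If $N\le j+n$ this is impossible for large $m$. Otherwise, on a set of times of $\phi$-measure at least $1/2$, all the numbers $\max F-F(r_k)$ with $j\le k\le j+n$ are at most $C_nm^{-1/2}$. By analyticity, $\mu(\max F-F(r_k)\le\eta)\le C\eta^\theta$ for some $\theta>0$. Independence, stationarity and Markov's inequality now bound the probability by $C_nm^{-n\theta/2}$. Since $n$ is arbitrary, the lemma follows.
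\end{proof}

\begin{lemma}\label{lem exit}
Suppose $|x(t)-a|\le2\rho$ and $\dot x(t)\le0$, and that the trajectory does not linger on $[t,t+m]$. Then $x$ reaches $a-5\rho$ by time $t+m$, without first exceeding $x(t)+\rho/4$. The reflected statement holds at $b$.
\end{lemma}

\begin{proof}
While $|x-a|\le5\rho$, equation \eqref{r} gives $\ddot x\le2(\max F-F(x))\le C\rho^2$. Choose $c_1$ so that $C\rho^2m^2\le\rho/4$. Then up to time $t+m$, and as long as it remains in $[a-5\rho,a+5\rho]$, the function $x$ stays below $x(t)+\rho/4$. It must leave this interval, and it can only do so on the left.
\end{proof}

A \emph{sojourn} is a maximal time interval during which $r_j\in(a+2\rho,b-2\rho)$ modulo $2\pi$. Let $Z_n$ be the event that a sojourn with length in $[n-3m,n]$ begins during $[0,m+1]$. The next lemma uses the counting argument behind Kac's formula \cite{Kac}.

\begin{lemma}\label{lem kac}
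There is an integer $n\in[T,2T]$ with $\PP(Z_n)\le Cm^2T^{-2}$.
\end{lemma}

\begin{proof}
Sojourns of length at least $T/2$ begin at least $T/2$ apart. By stationarity, the expected number of them beginning in $[0,m+1]$ is at most $2(m+1)/T$. Each is counted by at most $3m+1$ values of $n$. Hence $\sum_{n=T}^{2T}\PP(Z_n)\le Cm^2/T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm shear}}

We use a quantitative form of Wa\.zewski's shooting argument \cite{Waz}. Take $n$ from Lemma \ref{lem kac}. Consider initial conditions with
\begin{equation}\label{entry}
a+\rho/2\le x(0)\le a+\rho,\qquad w:=\dot x(0)\in[-v_0,v_0].
\end{equation}
We vary $w$, keeping fixed the angles, the sum $p_j+p_{j+1}$ and the other momenta. Put
$$
\overline x(t)=\frac1\ell\int_t^{t+\ell}x(u)\,du,\qquad
\overline G(t,s)=\frac1\ell\int_t^{t+\ell}G_{jj}(u,s)\,du .
$$
Then $\partial_w\overline x(t)=\frac12\overline G(t,0)$.

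\medskip
(i) \emph{A function which records the side of exit.} Choose a smooth $\chi\ge0$ on $\R$ with $|\chi'|\le C\rho^{-2}$. Require it to vanish within distance $\rho$ of $[a,b]$, and to equal $2v_1/\rho$ at distance at least $2\rho$. Let $\widetilde\chi=\chi$ on $[a,\infty)$ and $\widetilde\chi=-\chi$ on $(-\infty,a)$. Let $\phi$ be a fixed smooth probability density supported in $(0,1)$. Define
$$
\Lambda(t)=\int_0^t\chi(\overline x(u))\,du,\qquad
\Psi=\int_0^n\widetilde\chi(\overline x(t))\,\phi(\Lambda(t))\,dt .
$$

Let $t_1$ be the first time at which $x$ is at distance $3\rho$ from $[a,b]$. Up to time $t_1$ we have $|\dot x|\le v_1$ and $|\overline x-x|\le\rho/100$. If $t_1<\infty$, then $\chi(\overline x)=2v_1/\rho$ during the last $\rho/(2v_1)$ units of time before $t_1$, so $\Lambda(t_1)\ge1$. Consequently bond $j$ is poised at every time in
$$
E=\{t\in[0,n]:\ \Lambda(t)<1,\ \overline x(t)\notin(a-\rho,b+\rho)\}.
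$$
It is also poised at time $0$.

The function $\Psi$ is smooth in $w$, and $\Psi=\pm1$ at $w=\pm v_0$. Differentiate, using that $\Lambda$ is non-decreasing and that $\int\chi(\overline x)|\phi'(\Lambda)|\,dt\le C$. This gives
\begin{equation}\label{dPsi}
2\le\int_{-v_0}^{v_0}|\partial_w\Psi|\,dw,\qquad
|\partial_w\Psi|\le C\rho^{-2}\int_E|\overline G(t,0)|\,dt .
\end{equation}

\medskip
(ii) \emph{Where $\Psi$ can vary.} Suppose there is no lingering within $[0,n+m]$. Let $\tau$ be the exit time of $x$ from $(a-\rho/2,b+\rho/2)$.

If $\tau\ge n$ then $\Psi=0$. If $\tau\le n-m$, apply Lemma \ref{lem exit} at time $\tau$. It shows that $\Lambda$ reaches $1$ by time $n$, with only one side of $[a,b]$ contributing. So $\Psi=\pm1$.

There remains the case $n-m<\tau<n$, in which $E\subset[n-m,n]$. We claim that then $x\in(a+2\rho,b-2\rho)$ throughout $[m,\tau-m)$. At a first visit to $b-2\rho$ we have $\dot x\ge0$, so Lemma \ref{lem exit} forces an exit within time $m$. This excludes the upper end. Next suppose $x(t)\le a+2\rho$ for some $t\in[m,\tau-m)$. By the same lemma, $\dot x>0$ at every time up to $t$ at which $x\le a+2\rho$. Going backwards from $t$, we find that $x$ stays in $(a-\rho/2,a+2\rho]$ on all of $[0,t]$. This is lingering, and the claim follows.

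So in the remaining case a sojourn with length in $[n-3m,n]$ begins in $[0,m]$. Finally, $\partial_w\Psi=0$ almost everywhere on the set where $\Psi\in\{-1,0,1\}$.

\medskip
(iii) \emph{Averaging.} Under $\mu$ the variable $w$ is Gaussian and independent of the coordinates held fixed. The condition on $x(0)$ in \eqref{entry} has probability at least $c\rho$. Hence by \eqref{dPsi} the expectation of $\int_E|\overline G(t,0)|\,dt$, over the event that \eqref{entry} holds and $\Psi\notin\{-1,0,1\}$, is at least $c\rho^3$.

By stationarity we may move the origin of time to $s\in[\ell,2\ell]$ and average over $s$. Split the integral over $E$ into intervals $[S,S+\ell]$ with $S\in\ell\Z\cap[0,n]$. For $S+\ell\le t\le S+3\ell$, the Cauchy--Schwarz inequality gives $\int_\ell^{2\ell}|\overline G(t,s)|\,ds\le\sigma_S$. Together with steps (i) and (ii) this yields
$$
c\rho^3\le\sum_{S\ge n-m-1}\E[\sigma_S;\A_S\cap Z_n]+\sum_S\E[\sigma_S;\A_S\cap B].
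$$
The first sum has at most $Cm/\rho$ terms, and the second at most $CT/\rho$. So there are $S$ and an event $Z$, equal to $Z_n$ or $B$, for which one of the following holds:
\begin{align*}
\E[\sigma_S;\A_S\cap Z]&\ge cm^{-9} &&\text{and}& \PP(Z)&\le Cm^2T^{-2},\\
\E[\sigma_S;\A_S\cap Z]&\ge T^{-2} &&\text{and}& \PP(Z)&\le T^{-10}.
\end{align*}
In either case the event $\sigma_S<T^{3/2}$ carries at most a quarter of the expectation. So does the event $D_S>C_2T$ if $C_2$ is large, by \eqref{Dtail} and the bound $\sigma_S\le Ce^{2C_1T}$.

By \eqref{Dtail} we also have $\E[D_S;Z]\le m\PP(Z)+Ce^{-cm}$. Apply the Cauchy--Schwarz inequality to $\sigma_S=(\sigma_SD_S^{-1/2})D_S^{1/2}$. The expectation in the theorem is then at least $cm^{-21}T^2$ in the first case, and at least $T^5$ in the second. Lastly $S\ge1$, because $\sigma_S\le C$ for $S<1$. \qed

\section{Independent kicks}\label{sec kicks}

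We return to \eqref{sde}, with $\gamma$ small. Put
$$
L=\log(1/\gamma),\qquad T=\lfloor c_0L\rfloor,\qquad R=C_2T .
$$
The constant $c_0$ is taken so small that $e^R$, and each of the finitely many factors $e^{CT}$ below, is at most $\gamma^{-1/20}$. Note that $\rho$ and $\ell$ are of the order of a negative power of $L$.

\subsection{Boxes and cells}

Let $t_*$ be a multiple of $4T$, and divide $[0,t_*]$ into \emph{windows} of length $4T$. A \emph{box} consists of a window and a bond $j\equiv1$ modulo $\lceil10L\rceil$. Each window has between $cN/L$ and $N$ boxes.

A \emph{cell} $\mathsf c$ of a box is a time interval $[t_{\mathsf c},t_{\mathsf c}+5\ell]$ in its window. Let $S$ be given by Theorem \ref{thm shear} for the bond $j$. Consider the $T$ \emph{pairs} of cells which begin at times $i$ and $i+S$ after the start of the window, for $i=0,\dots,T-1$. Each pair overlaps at most two others. Keep at least $T/3$ of the pairs, in such a way that all the cells kept are disjoint. These choices are not random.

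A cell $\mathsf c$ is \emph{eligible} if two conditions hold at time $t_{\mathsf c}$. First, bond $j$ is weakly poised; let $\varsigma=\pm$ be the sign of $V'''(r_j)$. Second, some $k\in(j,j+R]$ has weak type $-\varsigma$. The least such $k$ is called the \emph{partner} of $j$, and we put $D_{\mathsf c}=k-j$.

Fix a smooth $\zeta$ with values in $[0,1]$, supported in $(0,5\ell)$, equal to $1$ on $[\ell,4\ell]$, and with $|\zeta''|\le C\ell^{-2}$. For an eligible cell define
$$
H_{\mathsf c}(t)=\varsigma\,\zeta(t-t_{\mathsf c})\,(e_{j+1}+\dots+e_k),
\qquad
\alpha_{\mathsf c}=c_2\bigl(\gamma\ell^3/D_{\mathsf c}\bigr)^{1/2},
$$
where $c_2$ is a small constant. Adding $\xi H_{\mathsf c}$ to the path changes $r_j$ by $\varsigma\xi\zeta$ and, if $k<N$, changes $r_k$ by $-\varsigma\xi\zeta$. No other bond changes. The partner is chosen so that $V''$ increases with $\xi$ on both bonds.

These shifts do not alter the data which determine eligibility or partners, for any cell. So they commute. The coordinate $\varsigma\int_{t_{\mathsf c}}^{t_{\mathsf c}+2\ell}\dot r_j\,dt$ increases by $\xi$ under the shift for $\mathsf c$, and is unchanged by the other shifts. Hence there is a unique decomposition
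$$
q=q^0+\sum_{\mathsf c\ \mathrm{eligible}}\xi_{\mathsf c}H_{\mathsf c},
\qquad \xi_{\mathsf c}\in I_{\mathsf c}=[-\alpha_{\mathsf c}/2,\alpha_{\mathsf c}/2),
$$
in which the coordinate of $q^0$ for each eligible $\mathsf c$ lies in $\alpha_{\mathsf c}\Z$.

\begin{lemma}\label{lem indep}
Given $q^0$, the $\xi_{\mathsf c}$ are independent and have positive continuous densities on the intervals $I_{\mathsf c}$.

Call an eligible cell \emph{active} if
\begin{itemize}
\item[(a)] the density of $\xi_{\mathsf c}$ varies by at most a factor $2$, and
\item[(b)] along $q^0$, bond $j$ and its partner stay within $\rho/8$ of their values at time $t_{\mathsf c}$ during the cell.
\end{itemize}
Given the past at time $t_{\mathsf c}$, an eligible cell is active with probability at least $9/10$.
\end{lemma}

\begin{proof}
For fixed numbers $\beta_{\mathsf c}$, the path $q+\sum\beta_{\mathsf c}H_{\mathsf c}$ solves \eqref{sde} with $dW$ replaced by $dW+\sum f_{\mathsf c}(\beta_{\mathsf c})\,dt$. Here
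$$
f_{\mathsf c}(\beta)=(2\gamma\Theta)^{-1/2}\Bigl(\beta(\ddot H_{\mathsf c}+\gamma\dot H_{\mathsf c})+\nabla U(q+\beta H_{\mathsf c})-\nabla U(q)\Bigr).
$$
The $f_{\mathsf c}$ are adapted and bounded, and their supports in (site, time) are disjoint. By Girsanov's theorem, the law of the path is preserved if we apply the shift and weight by $\prod_{\mathsf c}w_{\mathsf c}(\beta_{\mathsf c};q)$, where
$$
\log w_{\mathsf c}(\beta;q)=-\int f_{\mathsf c}(\beta)\cdot dW-\frac12\int|f_{\mathsf c}(\beta)|^2dt .
$$
Each integrand is $C^1$ in time, so after integration by parts these weights are defined pathwise and are continuous in $\beta$. Thus the law is quasi-invariant under the group of shifts. Its conditional measure on the orbit of $q$ is proportional to $\prod w_{\mathsf c}(\beta_{\mathsf c};q)\,d\beta_{\mathsf c}$. Conditioning on $q^0$ restricts this product measure to a product of intervals. This proves the first assertion.

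We have $f_{\mathsf c}(0)=0$ and $\|\partial_\beta f_{\mathsf c}\|_{L^2}\le C(D_{\mathsf c}/\gamma\ell^3)^{1/2}=Cc_2/\alpha_{\mathsf c}$. Integrating in $\beta$ and using the It\^o isometry, the conditional expectation of $\sup_{|\beta|\le\alpha_{\mathsf c}}|\log w_{\mathsf c}(\beta;q)|$ is at most $Cc_2$. So (a) holds with conditional probability at least $19/20$ if $c_2$ is small.

The forces are bounded and the noise is small. So with conditional probability at least $19/20$ both bonds have speed at most $v_1+3$ throughout the cell. They then move by at most $\rho/20$ along $q$, and (b) follows because $\alpha_{\mathsf c}\le\sqrt\gamma$.
\end{proof}

Let $\G$ be generated by $q^0$ and by the $\xi_{\mathsf c}$ of the eligible cells which are not active. From now on $\xi=(\xi_{\mathsf c})$ lists only the active cells. The \emph{reference path} is the $\G$-measurable path with $\xi=0$. We apply Section \ref{sec frame} to it, taking as pieces the bond $j$ and its partner (if $k<N$) over each active cell.

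The change $v$ in $V''$ on the pieces of $\mathsf c$ depends only on $\xi_{\mathsf c}$, and extends holomorphically to $|\xi_{\mathsf c}|\le3\alpha_{\mathsf c}$. By (b) and the choice of signs, on this disc
\begin{equation}\label{mono}
|v|\le C\alpha_{\mathsf c}\,\zeta(t-t_{\mathsf c}),\qquad
\re\frac{\partial v}{\partial\xi_{\mathsf c}}\ge c\rho^\nu\,\zeta(t-t_{\mathsf c}).
\end{equation}

\subsection{Shear along the random path}

Let $\mathsf p=(\mathsf c,\mathsf c')$ be a pair. Consider the norm of the operator with kernel $G_{jj}$, from $L^2[t_{\mathsf c}+\ell,t_{\mathsf c}+4\ell]$ to $L^2[t_{\mathsf c'}+\ell,t_{\mathsf c'}+4\ell]$. Let $\sigma_{\mathsf p}$ be the infimum of this norm over all the paths with $\xi\in\prod I_{\mathsf c}$. Call $\mathsf p$ \emph{good} if both cells are active and $\sigma_{\mathsf p}\ge T^{3/2}/2$. Define the $\G$-measurable variable
$$
Y_{\mathsf p}=\frac{\sigma_{\mathsf p}^2}{\max(D_{\mathsf c},D_{\mathsf c'})}\quad\text{if }\mathsf p\text{ is good},\qquad Y_{\mathsf p}=0\quad\text{otherwise}.
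$$

\begin{proposition}\label{prop Y}
For every pair, $\E Y_{\mathsf p}\ge cT^{2-22\e}$.
\end{proposition}

\begin{proof}
The state at time $t_{\mathsf c}$ has law $\mu$. Let $(\hat q,\hat p)$ be the Hamiltonian trajectory from this state, and define $\sigma_S$ and $D_S$ using it. Condition on a state in the event of Theorem \ref{thm shear}. We may also assume that $\sum_ke^{-|k-j|}|p_k(t_{\mathsf c})|\le\gamma^{-1/2}$, since the states excluded contribute at most $C\gamma e^{CT}\le1$ to the expectation in that theorem.

By Gronwall's and Markov's inequalities, with conditional probability at least $9/10$,
\begin{equation}\label{close}
\sup_{t_{\mathsf c}\le t\le t_{\mathsf c'}+5\ell}\ \sum_ke^{-|k-j|}\bigl(|q_k-\hat q_k|+|p_k-\hat p_k|\bigr)\le CT^2e^{CT}\sqrt\gamma\le\gamma^{1/3}.
\end{equation}
On this event the two trajectories differ by at most $\gamma^{1/4}$ at all sites within $R+1$ of $j$. Along $\hat q$, bond $j$ is poised at some time in each cell and moves by at most $\rho/20$ during the cell. So both cells are eligible, with $D_{\mathsf c},D_{\mathsf c'}\le D_S$.

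Changing $\xi$ moves each bond by at most $\sqrt\gamma$. By Duhamel's formula, \eqref{LR} and \eqref{close}, the kernel $G_{jj}$ for any of the resulting paths differs from the Hamiltonian one by at most $CTe^{CT}\gamma^{1/3}\le1$. Hence $\sigma_{\mathsf p}\ge\sigma_S-1\ge\sigma_S/2$.

By Lemma \ref{lem indep}, with conditional probability at least $7/10$ the bound \eqref{close} holds and both cells are active. Then $Y_{\mathsf p}\ge\sigma_S^2/(4D_S)$, and Theorem \ref{thm shear} gives the result.
\end{proof}

\section{Reordering the kicks}\label{sec order}

For an active cell let $g_{\mathsf c}(\xi_{\mathsf c})$ be the propagator of \eqref{frame} with only the pieces of $\mathsf c$ present. For a box $\mathsf b$ let $g_{\mathsf b}$ be the product of the $g_{\mathsf c}$ in that box, in the order of time. Let $\widetilde g$ be the product of all the $g_{\mathsf b}$, taken window by window, and in order of increasing $j$ within each window. Then $\widetilde g=g_{\tilde o}$ for an ordering $\tilde o$. Given $\G$, the factors $g_{\mathsf b}$ are independent.

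Write $\Phi^0$ for the propagator of the reference path over $[0,t_*]$. The true propagator is $\Phi_{t_*}=\Phi^0g_o$, where $o$ is the natural ordering.

\begin{theorem}\label{thm order}
Almost surely,
$$
\E\bigl[\log\Delta(\Phi^0\widetilde g)\,\big|\,\G\bigr]\le\E\bigl[\log\Delta(\Phi_{t_*})\,\big|\,\G\bigr]+\gamma^2Nt_* .
$$
\end{theorem}

The proof uses spectral averaging and fractional moments, as in the theory of random Schr\"odinger operators \cite{Weg,AM}. All expectations in this section are conditional on $\G$.

\begin{lemma}\label{lem rank}
Let $\Gamma$ be a $\G$-measurable trace class operator with $\im\langle u,\Gamma u\rangle\ge0$ for all $u$. Suppose $\det(I-\Gamma v)\ne0$ for almost every $\xi$. Let $\Gamma'=\Gamma+e\,\phi\otimes\phi$, where $e\in(-1,1)$ and $\phi$ is a real unit vector supported on the pieces of two active cells, both independent of $\xi$. Then $\det(I-\Gamma'v)\neq0$ for almost every $\xi$, and
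$$
\E\log^+\left|\frac{\det(I-\Gamma'v)}{\det(I-\Gamma v)}\right|\le C|e|^{2/3}.
$$
\end{lemma}

\begin{proof}
The ratio of the determinants is $1-e\tau$, where $\tau=\langle\phi,v(I-\Gamma v)^{-1}\phi\rangle$. Call the two cells $\mathsf c$ and $\mathsf c'$. Fix the other variables, and write
$$
\xi_{\mathsf c}=\alpha_{\mathsf c}(z+s),\qquad \xi_{\mathsf c'}=\alpha_{\mathsf c'}(z-s).
$$
Then $(s,z)\in[-\frac12,\frac12]^2$, with density at most $8$. Fix $s$ such that $\det(I-\Gamma v)$ is not identically zero in $z$. Let $z$ vary in the half disc $\{|z|<2,\ \im z>0\}$. By \eqref{mono} we have $\im v\ge0$ everywhere, and $\im v>0$ at every point of the two cells where $\zeta>0$.

Suppose $(I-\Gamma v)f=\psi$, and put $u=vf$. Then
\begin{equation}\label{im}
\im\langle\psi,u\rangle=\int_\Sigma(\im v)|f|^2+\im\langle u,\Gamma u\rangle\ \ge\ \int_\Sigma(\im v)|f|^2 .
\end{equation}
If $\psi=0$, then $f$ vanishes wherever $v$ depends on $z$. So $f$ is a null vector for every $z$, and hence $f=0$. Thus $\tau$ is holomorphic in the half disc.

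Taking $\psi=\phi$ in \eqref{im} gives $\im\tau\ge0$. At $z=i$, \eqref{mono} gives $|v|^2\le C\sqrt\gamma\rho^{-\nu}\im v\le\im v$ on the two cells. Therefore
$$
|\tau(i)|^2\le\int_{\mathsf c\cup\mathsf c'}|vf|^2\le\im\tau(i),
$$
and so $|\tau(i)|\le1$. In particular $1-e\tau$ is not identically zero, which proves the first assertion.

The function $\re(-i\tau)^{2/3}$ is harmonic and at least $\frac12|\tau|^{2/3}$. Harmonic measure for the half disc, seen from $i$, dominates a multiple of Lebesgue measure on $[-1,1]$. By Fatou's lemma, $\int_{-1}^1|\tau(z)|^{2/3}dz\le C|\tau(i)|^{2/3}\le C$. Finally $\log^+|1-e\tau|\le C|e\tau|^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm order}]
By Lemma \ref{lem frame}, the operator $\Gamma_{\tilde o}-\Gamma_o=K_{\tilde o}-K_o$ is real and symmetric. Its block between two cells vanishes unless they lie in the same window, in boxes with different bonds $j\neq j'$.

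In that case the kernel of the block is $\pm G_{kl}(t,s)$, restricted to $t>s$ or to $t<s$. Here $|k-l|\ge|j-j'|-R\ge0.9|j-j'|$. Since $G_{kl}$ and $\partial_tG_{kl}$ vanish at $t=s$, the block maps $L^2$ into $H^2$. By \eqref{LR} its singular values satisfy
$$
s_i\le Ci^{-2}e^{4C_1T-0.9|j-j'|}\le Ci^{-2}e^{-0.8|j-j'|}.
$$
The block and its transpose together form a symmetric operator with eigenvalues $\pm s_i$. Its eigenvectors are real and supported on the two cells.

Hence $\Gamma_{\tilde o}-\Gamma_o=\sum_ne_n\,\phi_n\otimes\phi_n$ in trace norm, with each term as in Lemma \ref{lem rank}. A box has at most $2T$ cells, and $|j-j'|$ is a non-zero multiple of $\lceil10L\rceil$. So
$$
\sum_n|e_n|^{2/3}\le CT^2\gamma^5Nt_* .
$$
Add the terms one at a time, starting from $\Gamma_o$, for which the determinant is non-zero by \eqref{fred}. The determinant is continuous in trace norm, so summing the bounds of Lemma \ref{lem rank} and using \eqref{fred} proves the theorem.
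\end{proof}

\section{Contribution of one box}\label{sec box}

Define the contraction $Q_{\mathsf b}=\E[\U(g_{\mathsf b})\mid\G]$ on $L^2(\R^{2N})$.

\begin{theorem}\label{thm box}
For every box,
$$
1-\|Q_{\mathsf b}\|^2\ \ge\ c\gamma\rho^{2\nu+3}\sum_{\mathsf p\in\mathsf b}Y_{\mathsf p}.
$$
\end{theorem}

\begin{proof}
Number the active cells of the box $1,\dots,M$ in order of time, where $M\le2T$. Let $\psi$ be a unit vector.

\medskip
(i) \emph{Almost invariance under each kick.} We telescope the loss of norm, as in the proof of the detectability lemma in \cite{AAV}. Put $\psi_0=\psi$ and $\psi_i=\E[\U(g_i(\xi_i))\mid\G]\,\psi_{i-1}$. By independence $\psi_M=Q_{\mathsf b}\psi$. Let
$$
\delta_i=\|\psi_{i-1}\|^2-\|\psi_i\|^2=\E\bigl[\|\U(g_i(\xi_i))\psi_{i-1}-\psi_i\|^2\,\big|\,\G\bigr],
$$
so that $\delta:=\sum_i\delta_i=1-\|Q_{\mathsf b}\psi\|^2$.

Each quarter of $I_i$ has probability at least $1/8$. So there are $\xi_i^-$ in the lowest quarter and $\xi_i^+$ in the highest quarter with
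$$
\|\U(g_i(\xi_i^\pm))\psi_{i-1}-\psi_i\|\le\sqrt{8\delta_i}.
$$
Put $P_i=g_i(\xi_i^-)\cdots g_1(\xi_1^-)$ and $P_0=I$, and define
$$
k_i=P_i^{-1}g_i(\xi_i^+)P_{i-1},\qquad \phi_i=\U(P_{i-1})^{-1}\psi_{i-1}.
$$
Then $\|\U(k_i)\phi_i-\phi_i\|\le2\sqrt{8\delta_i}$, and $\|\phi_i-\psi\|\le\sum_{l<i}\sqrt{8\delta_l}\le\sqrt{8M\delta}$. Hence for every $n\ge1$,
\begin{equation}\label{almost}
\|\U(k_i^n)\psi-\psi\|\le2n\sqrt{8\delta_i}+2\sqrt{8M\delta}.
\end{equation}

\medskip
(ii) \emph{The form of the kicks.} Take as a new reference the path with $\xi=\xi^-$ in this box and $\xi=0$ elsewhere. Then $k_i$ is the propagator of \eqref{frame} for the perturbation $w_i=v(\xi_i^+)-v(\xi_i^-)$ on cell $i$. By \eqref{mono} we have $0\le w_i\le C\alpha_i$, and $w_i\ge c\rho^\nu\alpha_i$ where $\zeta=1$. Put $B_i=w_i^{1/2}A$, with $A$ computed along the new reference. Formula \eqref{g} gives
$$
k_i=I+JB_i^\top S_iB_i,\qquad \|S_i-I\|+\|B_iJB_i^\top\|\le C\alpha_i .
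$$

Let $\mathsf p=(i,i')$ be a good pair, and put $x_{\mathsf p}=\|B_{i'}JB_i^\top\|$. Restricting this operator to bond $j$ and to the times where $\zeta=1$ gives
\begin{equation}\label{xp}
x_{\mathsf p}\ge c\rho^\nu\sqrt{\alpha_i\alpha_{i'}}\,\sigma_{\mathsf p},
\qquad\text{so that}\qquad
x_{\mathsf p}^2\ge c\gamma\rho^{2\nu+3}Y_{\mathsf p}.
\end{equation}
On the other hand $x_{\mathsf p}\le C\sqrt\gamma e^{CT}\le\gamma^{1/3}$ by \eqref{LR}.

\medskip
(iii) \emph{The hypotheses of Lemma \ref{lem gap}.} We may take $\eta=C\max(\alpha_i,\alpha_{i'})$ in that lemma. The numbers $D_{\mathsf c}$ lie in $[1,R]$, and $\sigma_{\mathsf p}\ge T^{3/2}/2$. So by \eqref{xp},
$$
\eta/x_{\mathsf p}\le CR^{1/4}\rho^{-\nu}T^{-3/2}\le CT^{-5/4+2\nu\e}.
$$

Next write $\Omega(z,z')=a_zJa_{z'}^\top$. Here $a_{(k,t)}$ is the row vector which gives $d_k^\top y(t)$ in terms of $(y,\dot y)$ at the start of cell $i$. Delete the entries of these vectors at sites further than $C_3T$ from $j$. If $C_3$ is a large constant, \eqref{LR} shows that this changes $B_{i'}JB_i^\top$ by at most $C\eta e^{-T}<x_{\mathsf p}/3$ in norm. What remains has rank at most $r=CT$.

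Thus at most $r$ singular values of $B_{i'}JB_i^\top$ exceed $x_{\mathsf p}/3$. Also $r\eta/x_{\mathsf p}\le CT^{-1/4+2\nu\e}$, which is small.

\medskip
(iv) \emph{Conclusion.} Lemma \ref{lem gap} and \eqref{almost}, with $n=\lceil100/x_{\mathsf p}\rceil$, give
$$
\tfrac14\le2n\bigl(\sqrt{8\delta_i}+\sqrt{8\delta_{i'}}\bigr)+4\sqrt{8M\delta}.
$$
If the last term is at most $1/8$, then $\delta_i+\delta_{i'}\ge cx_{\mathsf p}^2$ for every good pair. The pairs are disjoint, so $\delta\ge c\sum x_{\mathsf p}^2$. Otherwise $\delta\ge c/T\ge T\gamma^{2/3}\ge\sum x_{\mathsf p}^2$. In both cases \eqref{xp} gives the result, since $\psi$ was arbitrary.
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec proof}

Given $\G$, the matrix $\widetilde g$ is a product of the independent factors $g_{\mathsf b}$. By \eqref{Delta},
$$
\E\bigl[\Delta(\Phi^0\widetilde g)^{-1}\,\big|\,\G\bigr]
=\Bigl\langle\psi_*,\U(\Phi^0)\prod_{\mathsf b}Q_{\mathsf b}\,\psi_*\Bigr\rangle\le\prod_{\mathsf b}\|Q_{\mathsf b}\| .
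$$
Jensen's inequality and Theorem \ref{thm box} give
$$
\E\bigl[\log\Delta(\Phi^0\widetilde g)\,\big|\,\G\bigr]\ge\frac12\sum_{\mathsf b}\bigl(1-\|Q_{\mathsf b}\|^2\bigr)\ge c\gamma\rho^{2\nu+3}\sum_{\mathsf p}Y_{\mathsf p}.
$$
There are $t_*/4T$ windows, at least $cN/L$ boxes in each window, and at least $T/3$ pairs in each box. So there are at least $cNt_*/L$ pairs. Take expectations, and use Proposition \ref{prop Y} and Theorem \ref{thm order}. Since $\rho=c_1T^{-2\e}$ and $T=\lfloor c_0L\rfloor$, we obtain
$$
\frac1{t_*}\E\log\Delta(\Phi_{t_*})\ge cN\gamma L^{1-(28+4\nu)\e}-N\gamma^2 .
$$
Letting $t_*\to\infty$ in \eqref{h} gives
$$
h(N,\gamma)\ge N\gamma\bigl(cL^{1-(28+4\nu)\e}-1\bigr).
$$
Choose $\e$ so that $1-(28+4\nu)\e>\kappa$. Every smallness condition imposed on $\gamma$ depends only on $V$, $\Theta$ and $\e$, and the theorem follows. \qed

\appendix
\section{Appendix: a spectral gap for two kicks}\label{sec app}

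The following lemma makes no reference to the chain, and its constants are absolute.

\begin{lemma}\label{lem gap}
There is $c_*>0$ with the following property. For $i=1,2$ let $B_i$ be a linear map from $\R^{2N}$ to a real separable infinite-dimensional Hilbert space. Let $k_i=I+JB_i^\top S_iB_i$ be symplectic, with
$$
\|S_i-I\|\le\eta,\qquad\|B_iJB_i^\top\|\le\eta .
$$
Suppose $x=\|B_2JB_1^\top\|\in(0,1]$, that at most $r$ singular values of $B_2JB_1^\top$ exceed $x/3$, and that $r\eta\le c_*x$. Then, with $n=\lceil100/x\rceil$, every unit vector $\psi\in L^2(\R^{2N})$ satisfies
$$
\|\U(k_1^n)\psi-\psi\|+\|\U(k_2^n)\psi-\psi\|\ge\tfrac14 .
$$
\end{lemma}

\subsection{Growth of alternating words}

Put $g_i=k_i^n$. An \emph{alternating word} of length $l$ is a product of $l$ factors, which are alternately powers of $g_1$ and of $g_2$, with all exponents in $\{\pm1,\pm2\}$.

\begin{lemma}\label{lem words}
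Under the hypotheses of Lemma \ref{lem gap}, every alternating word of length $l$ has norm at least $c_B2^l$. Here $c_B>0$ depends only on $B_1$ and $B_2$.
\end{lemma}

\begin{proof}
Put $\theta=\eta/x$, so that $n\eta\le101\theta$. With $\Omega_i=B_iJB_i^\top$ we have
$$
B_ik_i=(I+\Omega_iS_i)B_i,\qquad k_i^{-1}=I-JB_i^\top S_i(I+\Omega_iS_i)^{-1}B_i .
$$
Summing a geometric series gives, for $\beta\in\{\pm1,\pm2\}$,
\begin{equation}\label{power}
g_i^\beta=I+\beta n\,JB_i^\top\bigl(I+O(\theta)\bigr)B_i .
\end{equation}
By the polar decomposition we may identify the two Hilbert spaces so that $Y=nB_2JB_1^\top$ is symmetric and non-negative. Then $nB_1JB_2^\top=-Y$ and $100\le\|Y\|\le101$.

Apply the factors of the word in turn to a vector $y\in\R^{2N}$. Suppose the $s$-th factor is a power of $g_i$. Just before it acts, let $z_s$ be the image of the current vector under $B_i$, and let $z_s'$ be its image under the other map. By \eqref{power},
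\begin{equation}\label{rec}
z_{s+1}=\beta_sYz_s+z_s'+O(\theta)|z_s|,\qquad z_{s+1}'=z_s+O(\theta)|z_s|,
\end{equation}
with $\beta_s\in\{\pm1,\pm2\}$. Let $u$ be a top unit eigenvector of $Y$. Take $y=JB_2^\top u$ if the first factor is a power of $g_1$, and $y=JB_1^\top u$ otherwise. Then $z_1=\pm xu$ and $|z_1'|\le\theta|z_1|$.

At most $r$ eigenvalues of $Y$ exceed $50$. So there is an interval $(\lambda_-,\lambda_+)\subset[50,100]$ of length at least $25/r$ which contains none of them. Split the spectrum into a low band $[0,12)$, a middle band $[12,\lambda_-]$ and a high band $[\lambda_+,101]$.

For $\lambda\ge12$ define $f_1(\lambda)=\beta_1\lambda$ and $f_{s+1}(\lambda)=\beta_{s+1}\lambda+1/f_s(\lambda)$. By induction, $|f_s-\beta_s\lambda|\le1$ and $|f_s'-\beta_s|\le\frac12$. So $|f_s|\ge\lambda-1$, and $|f_s|$ increases with slope at least $\frac12$.

On the middle and high bands put $e_1=z_1'$ and $e_s=z_s'-f_{s-1}(Y)^{-1}z_s$. On these bands \eqref{rec} becomes
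$$
z_{s+1}=f_s(Y)z_s+e_s+O(\theta)|z_s|,\qquad e_{s+1}=-f_s(Y)^{-1}e_s+O(\theta)|z_s|,
$$
where $|z_s|$ is still the norm of the whole vector.

Let $H_s$ be the norm of the high part of $z_s$. We claim that the middle part of $z_s$, the low part of $z_s$ and the low part of $z_s'$ all have norm at most $H_s$, and that $|e_s|\le C\theta H_s$ for a suitable absolute constant. This holds for $s=1$. If it holds for $s$, then:
\begin{itemize}
\item $H_{s+1}\ge(|f_s(\lambda_+)|-C'\theta)H_s\ge48H_s$;
\item the middle part of $z_{s+1}$ has norm at most $(|f_s(\lambda_-)|+C'\theta)H_s$;
\item the low parts of $z_{s+1}$ and $z_{s+1}'$ have norm at most $(25+C'\theta)H_s$;
\item $|e_{s+1}|\le|e_s|/11+O(\theta)H_s$.
\end{itemize}
Since $|f_s(\lambda_+)|-|f_s(\lambda_-)|\ge12/r$ and $\theta\le c_*/r$, the claim holds for $s+1$ when $c_*$ is small.

Thus $|z_{l+1}|\ge2^lx$. The vector $z_{l+1}$ is obtained from $y$ by applying the word and then $B_1$ or $B_2$, so the lemma follows.
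\end{proof}

\subsection{Proof of Lemma \ref{lem gap}}

We use the escape of the random walk on a free group, as in Kesten \cite{Kes}. Put $u=g_1g_2$ and $u'=g_1^2g_2^2$. In a reduced word in $u^{\pm1}$ and $u'^{\pm1}$, two powers of the same $g_i$ meet only between different letters of opposite sign. They then combine to an exponent $\pm1$. So a reduced word of length $l$ is an alternating word of length at least $l$.

Let $P$ be the self-adjoint operator $\frac14\bigl(\U(u)+\U(u^{-1})+\U(u')+\U(u'^{-1})\bigr)$. Let $l_s$ be the length after $s$ steps of the simple random walk on the free group with two generators. It increases with probability at least $3/4$ at each step, so $\E2^{-l_s}\le(7/8)^s$. By \eqref{Delta}, the bound $\Delta(\Phi)\ge\|\Phi\|/2$ and Lemma \ref{lem words},
$$
\langle\psi_*,P^s\psi_*\rangle\le C_B(7/8)^s .
$$
The operator $P$ preserves positivity. So the same bound, with another constant, holds for $|\langle\phi,P^s\phi\rangle|$ whenever $|\phi|$ is at most a multiple of $\psi_*$. Such $\phi$ are dense, and the spectral theorem gives $\|P\|\le7/8$.

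For a unit vector $\psi$, one of $\|\U(u)\psi-\psi\|$ and $\|\U(u')\psi-\psi\|$ is therefore at least $1/2$. Both are at most $2\|\U(g_1)\psi-\psi\|+2\|\U(g_2)\psi-\psi\|$. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem{AAV} A. Anshu, I. Arad and T. Vidick. Simple proof of the detectability lemma and spectral gap amplification. \emph{Phys. Rev. B}, 93:205142, 2016.

\bibitem{Bax} P. H. Baxendale. Instability of a nonlinear oscillator with small friction and small additive noise. arXiv:2606.11389, 2026.

\bibitem{BG} P. H. Baxendale and L. Goukasian. Lyapunov exponents for small random perturbations of Hamiltonian systems. \emph{Ann. Probab.}, 30:101--134, 2002.

\bibitem{BBPS} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. \emph{Invent. Math.}, 227:429--516, 2022.

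\bibitem{BPS} J. Bedrossian and S. Punshon-Smith. Chaos in stochastic 2d Galerkin--Navier--Stokes. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem{BXY} A. Blumenthal, J. Xue and Y. Yang. Lyapunov exponents for random perturbations of coupled standard maps. \emph{Comm. Math. Phys.}, 389:121--151, 2022.

\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai. Spacetime chaos in coupled map lattices. \emph{Nonlinearity}, 1:491--516, 1988.

\bibitem{CCP} L. Casetti, C. Clementi and M. Pettini. Riemannian theory of Hamiltonian chaos and Lyapunov exponents. \emph{Phys. Rev. E}, 54:5969--5984, 1996.

\bibitem{Dro} R. Drogin. Quantitative Furstenberg theory for large random matrices. arXiv:2608.22543, 2026.

\bibitem{Fur} H. Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.}, 108:377--428, 1963.

\bibitem{JP} R. Jost and A. Pais. On the scattering of a particle by a static potential. \emph{Phys. Rev.}, 82:840--851, 1951.

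\bibitem{Kac} M. Kac. On the notion of recurrence in discrete stochastic processes. \emph{Bull. Amer. Math. Soc.}, 53:1002--1010, 1947.

\bibitem{Kes} H. Kesten. Symmetric random walks on groups. \emph{Trans. Amer. Math. Soc.}, 92:336--354, 1959.

\bibitem{LPR} R. Livi, A. Politi and S. Ruffo. Distribution of characteristic exponents in the thermodynamic limit. \emph{J. Phys. A}, 19:2033--2040, 1986.

\bibitem{MSH} J. C. Mattingly, A. M. Stuart and D. J. Higham. Ergodicity for SDEs and approximations: locally Lipschitz vector fields and degenerate noise. \emph{Stochastic Process. Appl.}, 101:185--232, 2002.

\bibitem{PW} M. A. Pinsky and V. Wihstutz. Lyapunov exponents of nilpotent It\^o systems. \emph{Stochastics}, 25:43--57, 1988.

\bibitem{Rue} D. Ruelle. Large volume limit of the distribution of characteristic exponents in turbulence. \emph{Comm. Math. Phys.}, 87:287--302, 1982.

\bibitem{Sin} Ya. G. Sinai. A remark concerning the thermodynamical limit of the Lyapunov spectrum. \emph{Internat. J. Bifur. Chaos}, 6:1137--1142, 1996.

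\bibitem{Vir} A. D. Virtser. On products of random matrices and operators. \emph{Theory Probab. Appl.}, 24:367--377, 1979.

\bibitem{Waz} T. Wa\.zewski. Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires. \emph{Ann. Soc. Polon. Math.}, 20:279--313, 1947.

\bibitem{Weg} F. Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B}, 44:9--15, 1981.

\end{thebibliography}

\end{document}
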